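\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\SD}{\mathsf{SD}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\hi}{\mathsf{hi}}
\newcommand{\lo}{\mathsf{lo}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Ord}{\mathsf{Ord}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Greedy Matching in Cube-Root and\\
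Comparator Circuits in Fourth-Root Parallel Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the parallel complexity of serial dictatorship ($\SD$), of greedy
(lexicographically first maximal) matching, and of the comparator circuit
value problem. The last two are the classical complete problems for the class
$\CC$. The best published bound that we know for them is $\Ot(\sqrt m)$ time
on instances with $m$ edges or gates, and dates from the early 1990s. For
$\SD$ with complete lists, this is no faster than serving the applicants one
at a time.

We give exact deterministic algorithms, using polynomially many processors,
that:
\begin{enumerate}[label=(\arabic*)]
\item evaluate a comparator circuit of width $w$, however deep, in time
      $\Ot(\sqrt w)$;
\item evaluate a comparator circuit with $m$ gates and depth $d$ in time
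      $\Ot(\min\{m^{1/4},\sqrt d\})$;
\item find the greedy matching of a graph with $n$ vertices and $m$
      arbitrarily ordered edges in time $\Ot(\min\{n^{1/3},m^{1/4}\})$.
\end{enumerate}
Our approach resembles the filtering idea with which Gonczarowski and Thomas
bound one applicant's effect on $\SD$: discard the steps whose outcome is
forced, and study what remains. We show how to filter in parallel. A smoothed
circuit, evaluated by analytic continuation, certifies most of the circuit's
output ones and never certifies a wrong one. Applied to an auxiliary circuit
that tracks the order among the wires, it removes half of the gates at once.
\end{abstract}

\section{Introduction}

Dormitory rooms, course seats and school places are often assigned by serial
dictatorship (henceforth, $\SD$): applicants are put in a queue, and each
takes her favorite among the positions still open. More generally, one can
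scan the edges of a graph in a given order and keep each edge whose endpoints
are both free. The result is the \emph{greedy}, or lexicographically first
maximal, matching. These procedures look thoroughly sequential, since the
first choice can change all later ones.

How sequential they really are has been open since the 1980s
\cite{AM87,MS92}; see \cite[Appendix B.8]{GHR95} and \cite{CFL14}. Greedy
matching is equivalent under logspace reductions to evaluating a
\emph{comparator circuit}, whose gates map two bits to their AND and their OR
and whose wires cannot be copied. The two problems are complete for the class
$\CC$ \cite{MS92}. They are not known to be in $\NC$, nor to be
$\mathsf P$-complete.

The classical algorithms rest on one observation: flipping an input of a
comparator circuit changes the values along a single path, which pointer
jumping can find. This evaluates a circuit with $w$ inputs in time $\Ot(w)$.
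It also leads to time $\Ot(\sqrt m)$ for $m$ gates, a bound attributed to
Soroker (see \cite{MS92,GHR95}). The interior point method of \cite{FMP00},
which handles general stable matching, stops at $\Ot(\sqrt m)$ as well. On a
dense graph with $n$ vertices, all of these take about $n$ steps.%
\footnote{Throughout, ``time'' is time on a PRAM with polynomially many
processors, and $\Ot$ hides factors polylogarithmic in the input length.}

This leaves three questions, all of which we answer affirmatively.
\begin{enumerate}[label=(\arabic*)]
\itemsep0em
\item Width Question: Can a deep circuit of width $w$ be evaluated in time
      much less than $w$?
\item Size Question: Can a circuit with $m$ gates be evaluated in time much
      less than $\sqrt m$?
\item Matching Question: Can a dense greedy matching be found in time much
      less than $n$?
\end{enumerate}

Our method has an analogue in the work of Gonczarowski and Thomas \cite{GT24}. They
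measure an unknown report's effect on a mechanism by how concisely it can be
described. For $\SD$, they delete every list entry that cannot matter under
any report of the first applicant, and two entries per applicant survive. Our
algorithm performs a similar kind of filtering. The role of the unknown report
is played by whatever a fast numerical computation fails to determine.

That computation is a \emph{soft run} (Section~\ref{sec:soft}). Each gate is
replaced by the map
\[
(a,b)\longmapsto\bigl(a+b-(a^p+b^p)^{1/p},\ (a^p+b^p)^{1/p}\bigr).
\]
Wires that should carry $0$ still carry exactly $0$, and all but $O(m/p^2)$
of the outputs that should carry $1$ carry at least $1/2$. We compute a soft
run in time $\Ot(p)$, regardless of the circuit's depth.

\paragraph{Width Question (Section~\ref{sec:width}).}
On a deep, narrow circuit, the loss $m/p^2$ exceeds the number of outputs, so
a soft run may reveal nothing. We therefore run a different circuit, which
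has a wire for each \emph{pair} of coexisting wires. Its outputs say, for
each original gate, which input is at least as large as the other. A gate for
which this is known can be deleted. The new circuit spends only $O(w)$ gates
per answer, so $p=O(\sqrt w)$ suffices to delete half of the gates.

\begin{theorem}[Informal; see Theorem~\ref{thm:width}]
A comparator circuit of width $w$ can be evaluated in time $\Ot(\sqrt w)$.
\end{theorem}

\paragraph{Size Question (Section~\ref{sec:size}).}
Soft runs of a circuit and of its dual determine all but $O(m/p^2)$ of the
wires present at any moment. Because they make no false claims, the remaining
task is itself a narrow comparator circuit. Balancing $p$ against
$\sqrt{m/p^2}$ gives a fourth root.

\begin{theorem}[Informal; see Theorems~\ref{thm:size} and~\ref{thm:depth}]
A comparator circuit with $m$ gates and depth $d$ can be evaluated in time
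$\Ot(\min\{m^{1/4},\sqrt d\})$.
\end{theorem}

\paragraph{Matching Question (Section~\ref{sec:matching}).}
The size bound already gives $\Ot(\sqrt n)$ for greedy matching. To go lower,
we use the fact that mass moves in only one direction in a matching circuit.
This bounds the loss by $\Ot(n/p)$, however many edges there are.

\begin{theorem}[Informal; see Theorem~\ref{thm:matching} and
Corollary~\ref{cor:sd}]
Greedy matching on $n$ vertices, and $\SD$ with $n$ participants, can be
computed in time $\Ot(n^{1/3})$.
\end{theorem}

\paragraph{Discussion.}
Table~\ref{tab:results} collects our bounds. They have three limits. We do
not decide whether $\CC\subseteq\NC$, and we prove no lower bounds. We do not
try to economize on processors. Finally, reductions between $\CC$-complete
problems enlarge instances polynomially, so our exponents do not carry over
to stable matching with arbitrary preferences on both sides.

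\begin{table}[ht]
\centering
\caption{Parallel time with polynomially many processors.}
\label{tab:results}
\smallskip
\begin{tabular}{lccl}
\toprule
& Classical bound & This paper & \\
\midrule
Circuit drawn on $w$ lines & $\Ot(w)$ & $\Ot(\sqrt w)$
  & Theorem~\ref{thm:width}\\
Circuit with $m$ gates & $\Ot(\sqrt m)$ & $\Ot(m^{1/4})$
  & Theorem~\ref{thm:size}\\
Circuit of depth $d$ & $\Ot(d)$ & $\Ot(\sqrt d)$
  & Theorem~\ref{thm:depth}\\
Greedy matching or $\SD$, $n$ vertices & $\Ot(n)$ & $\Ot(n^{1/3})$
  & Theorem~\ref{thm:matching}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Paper Organization.}
Section~\ref{sec:prelims} fixes the model, and Section~\ref{sec:soft}
develops soft runs. Sections~\ref{sec:width}, \ref{sec:size}
and~\ref{sec:matching} then take up the three questions in order.

\subsection{Related work}

The class $\CC$ is due to Mayr and Subramanian \cite{MS92}. Cook, Filmus and
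L\^e \cite{CFL14} give several characterizations of it, and oracle evidence
that it is not contained in $\NC$. Zheng and Garg \cite{ZG19} relate it to
housing allocation. Greedy matching is easy to parallelize when the edge
order is uniformly random \cite{BFS12}; our order is adversarial.

Besides \cite{GT24}, the closest combinatorial work is that of G\'al and
Robere \cite{GR20} (see also \cite{CL22}). They delete gates whose inputs are
comparable under all assignments, and show that a circuit on $w$ lines needs
at most $\binom w2$ gates. Our deletion step is theirs, and our order circuit
is suggested by their way of following comparable pairs through a circuit.
What we add is that this bookkeeping is itself a comparator circuit, and one
that need only be evaluated approximately.

The analytic tools also have precedents. Our soft minimum is, up to sign, the
$p$-norm version of the Fischer--Burmeister function \cite{Fis92,CP08}. The
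quantity that we call heat is a complementarity gap, as in interior point
methods such as \cite{FMP00}. Predictor--corrector continuation is standard
\cite{AG90}, and the use of logarithmically many Taylor terms of a function
analytic in a strip follows Barvinok's method \cite{Bar16}.

\section{Preliminaries}\label{sec:prelims}

\begin{definition}
A \emph{(comparator) circuit} is a sequence of nodes joined by wires. Each
wire $c$ is emitted by one node, is consumed by one later node, and has a
value $\val(c)\in\{0,1\}$. There are three kinds of nodes.
\begin{itemize}
\itemsep0em
\item A \emph{source} is labeled by a bit and emits one wire with that value.
\item A \emph{gate} consumes two wires. It emits a \emph{lower} wire carrying
      their AND and an \emph{upper} wire carrying their OR.
\item A \emph{sink} consumes one wire.
\end{itemize}
To \emph{evaluate} a circuit is to compute the values of all its wires.
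\end{definition}

A \emph{moment} is a prefix of the sequence of nodes. A wire is \emph{live}
at a moment if it has been emitted and not yet consumed. It is
\emph{terminal} at that moment if it is live or has been consumed by a sink.
The \emph{width} of a circuit is the largest number of wires live at one
moment. Its \emph{depth} is the largest number of gates on a directed path.

The usual drawing of a comparator circuit on $w$ horizontal lines has width
$w$. Our definition also allows sources and sinks in the middle, so a narrow
circuit may have many inputs.

The \emph{dual} $C^*$ of a circuit $C$ is obtained by complementing every
source and exchanging the two outputs of every gate. By De Morgan's laws,
each wire has opposite values in $C$ and $C^*$.

We freely use the fact that sorting, prefix sums, pointer jumping, matrix
products, and reachability and longest paths in acyclic graphs take
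polylogarithmic time \cite{JaJ92}. All the transformations of circuits below
are built from these operations.

\section{Soft Runs}\label{sec:soft}

Fix an integer $p\ge2$. For $a,b\ge0$, let
\[
\hi(a,b)=(a^p+b^p)^{1/p},\qquad \lo(a,b)=a+b-\hi(a,b).
\]
Since $\max\{a,b\}\le\hi\le a+b$, we have $0\le\lo\le\min\{a,b\}$.

\begin{definition}
The \emph{soft run} of a circuit gives each wire a \emph{soft value}. A
source emits its bit. A gate with soft inputs $a,b$ emits $\lo(a,b)$ on its
lower wire and $\hi(a,b)$ on its upper wire.

A wire is \emph{faint} if its value is $1$ and its soft value is less than
$1/2$. The \emph{heat} of a gate is $(a-\lo)(b-\lo)$ if $\lo<1$, and is $0$
otherwise. We write $H_p(C)$ for the total heat of the gates of $C$.
\end{definition}

\subsection{What a Soft Run Reveals}

\begin{lemma}\label{lem:faint}
Every wire of value $0$ has soft value $0$. At every moment, at most
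$8H_p(C)$ terminal wires are faint.
\end{lemma}
\begin{proof}
The first claim follows by induction from $\lo(a,0)=\lo(0,b)=\hi(0,0)=0$.

For the second, let $\psi(z)=\max\{1-z,0\}^2$. Consider the sum of
$\psi(\text{soft value})$ over the terminal wires of value $1$. Sources and
sinks do not change this sum. Neither does a gate with an input of value $0$,
since it passes both soft values on unchanged.

At a gate with two inputs of value $1$, put $x=a-\lo$ and $y=b-\lo$. Then
$\hi=\lo+x+y$, and the sum grows by
\[
\psi(\lo+x+y)-\psi(\lo+x)-\psi(\lo+y)+\psi(\lo)
=\int_0^x\!\!\int_0^y\psi''(\lo+s+s')\,ds'\,ds.
\]
As $\psi''$ is $2$ below $1$ and $0$ above $1$, this is at most twice the
heat of the gate. So the sum never exceeds $2H_p(C)$. Each faint terminal
wire contributes more than $1/4$ to it.
\end{proof}

\begin{lemma}\label{lem:heat}
Consider a gate of positive heat, with soft inputs $0<a\le b$, and let
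$r=a/b$. Then
\[
b-\lo\le2\Bigl(\frac{1-r}{r}+\frac1p\Bigr)
\qquad\text{and}\qquad
\text{heat}\le\frac{4r^{p-2}}{p}\Bigl(1-r+\frac rp\Bigr)\le\frac{12}{p^2}.
\]
\end{lemma}
\begin{proof}
By Bernoulli's inequality,
\[
a-\lo=\hi-b=b\bigl((1+r^p)^{1/p}-1\bigr)\le\frac{ar^{p-1}}{p}.
\]
Hence $\lo\ge a/2$, and $\lo<1$ forces $a<2$. Also,
$b-\lo=(b-a)+(a-\lo)\le a\bigl(\frac{1-r}r+\frac1p\bigr)$. This gives the
first bound, and multiplying the two estimates gives the second. For the
third, note that
\[
(p-1)\,r^{p-2}(1-r)\le(1+r+\dots+r^{p-2})(1-r)\le1,
\]
so $r^{p-2}(1-r)\le2/p$.
\end{proof}

\subsection{Computing a Soft Run}

\paragraph{Building up to our algorithm.}
We put a floor and a ceiling on the output wires of every gate. When the
ceiling is far below the floor, all these wires sit near the floor and the
run is known. When the ceiling is high, we recover the soft run. We raise the
ceiling gradually. The key is that each gate maps a complex sector of angle
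$\Theta(1/p)$ into itself. The region in which the run is analytic therefore
does not shrink with depth, and we can raise the ceiling by a factor
$1+\Omega(1/p)$ in each step.

\begin{theorem}\label{thm:soft}
Given a circuit with at most $N$ wires and an integer $2\le p\le N$, all soft
values can be computed to within $1/10$ in time $p\cdot\polylog N$, using
$\poly(N)$ processors.
\end{theorem}

The proof occupies the rest of this subsection. Set
\[
\beta=\frac1{100N},\qquad\theta=\frac1{20p},\qquad\rho=\frac{\theta}{300N}.
\]
For real $t$, define the \emph{$t$-run} as follows. A source emits its bit
plus $\beta$. For each of its two outputs, a gate with inputs $a,b$ computes
\begin{equation}\label{eq:trun}
y=\lo(a,b)\ \text{ or }\ \hi(a,b),\qquad
y'=\frac{ye^t}{y+e^t},\qquad z=y'+\beta,
\end{equation}
and emits $z$. All of these numbers are positive.

\begin{lemma}\label{lem:end}
In every $t$-run, each $y$ and each wire value is at most $2N$. If
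$e^t\ge400N^3$, each wire is within $1/50$ of its soft value.
\end{lemma}
\begin{proof}
We have $\lo+\hi=a+b$ and $z\le y+\beta$. So the sum over terminal wires never
exceeds $N(1+\beta)$, which proves the first claim. If $e^t\ge400N^3$, it
follows that $|z-y|\le\beta+y^2e^{-t}\le2\beta$.

On the positive quadrant, the Jacobian of $(\lo,\hi)$ has nonnegative entries
and column sums $1$. By continuity, this map is nonexpansive in $\ell_1$ on
the closed quadrant. Thus the $\ell_1$ distance between the two runs, taken
over terminal wires, grows by at most $2\beta$ per emitted wire. It stays at
most $2\beta N=1/50$.
\end{proof}

We now pass to logarithms.

\begin{lemma}\label{lem:strip}
Let $g(a,b)$ be one of $\hi$, $\lo$, $ab/(a+b)$ and $a+b$. Then
\[
\ln g(e^u,e^v)=v+F(u-v),
\]
where $F$ is real on $\mathbb R$ and extends holomorphically to
$|\im\zeta|<2\theta$. On this strip, $|F'|\le1$ and $\re F'\ge0$.
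\end{lemma}
\begin{proof}
Each $g$ is homogeneous of degree one, so $F(\zeta)=\ln g(e^\zeta,1)$. Put
$P=e^\zeta\,\partial_1g(e^\zeta,1)$ and $Q=\partial_2g(e^\zeta,1)$. For real
$\zeta$, Euler's identity gives
\[
F=\ln(P+Q),\qquad F'=\frac1{1+Q/P}.
\]
It suffices to show that $P$ and $Q$ extend holomorphically to the strip,
with nonzero values whose arguments are at most $\pi/4$ in absolute value.
Indeed, both formulas then extend to the strip, and $\re(Q/P)\ge0$ gives the
bounds on $F'$.

For $a+b$, we have $P=e^\zeta$ and $Q=1$. For $ab/(a+b)$, we have
$P=e^\zeta/(1+e^\zeta)^2$ and $Q=e^{2\zeta}/(1+e^\zeta)^2$. These arguments
are at most $8\theta\le1/5$ in absolute value.

For the other two functions, put $\alpha=1-1/p$ and $\omega=e^{\pm p\zeta}$,
so that $|\arg\omega|<1/10$. The partial derivatives of $\hi$ have the form
$(1+\omega)^{-\alpha}$. Those of $\lo$ have the form
\[
1-(1+\omega)^{-\alpha}=\alpha\omega\int_0^1(1+s\omega)^{-\alpha-1}\,ds.
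\]
The integrand lies in the convex sector $|\arg|<2/10$. So both expressions
are nonzero and have $|\arg|<3/10$. Multiplying by $e^\zeta$ leaves
$|\arg|<4/10<\pi/4$.
\end{proof}

We record three consequences for $f(u,v)=v+F(u-v)$.
\begin{enumerate}[label=(\alph*)]
\itemsep0em
\item At real points, the partial derivatives of $f$ are nonnegative and sum
      to $1$. So $f$ is $1$-Lipschitz in $\ell_\infty$.
\item On the real line, $|F''|\le1/\theta$, by Cauchy's estimate for $F'$.
\item If $|\im u|,|\im v|<\theta$, then $\im f(u,v)$ lies between $\im u$ and
      $\im v$. This holds because
      $\im F(x+iy)=\int_0^y\re F'(x+is)\,ds$ lies between $0$ and $y$.
\end{enumerate}

Let $U(t)$ be the vector of logarithms of all the numbers $y,y',z$ in
\eqref{eq:trun}, in order of computation. It has at most $3N$ coordinates.
Each is a function from Lemma~\ref{lem:strip} of two arguments, each of which
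is an earlier coordinate, a real constant, or $t$.

By (a) and induction, $U$ is $1$-Lipschitz on $\mathbb R$. By (c) and
induction, each coordinate $U_i$ extends holomorphically to $|\im t|<\theta$
and satisfies $|\im U_i|<\theta$ there. Below, $\|\cdot\|$ is the
$\ell_\infty$ norm or its operator norm, and $|t|=O(\log N)$.

\begin{lemma}[Corrector]\label{lem:correct}
Given $v$ with $\|v-U(t)\|\le2\rho$, we can compute $U(t)$ to within $2^{-B}$
in time $\poly(B,\log N)$.
\end{lemma}
\begin{proof}
Write the defining equations as $U(t)=\Phi(U(t))$, and let $J(u)$ be the
Jacobian of $\Phi$. It is strictly triangular, and $\|J(u)\|\le1$ by (a).
Hence
\[
A=(I-J(v))^{-1}=\sum_{j<3N}J(v)^j
\]
has norm at most $3N$, and can be found by repeated squaring. By (b),
$\|J(u)-J(v)\|\le4\|u-v\|/\theta$.

The map $u\mapsto u+A(\Phi(u)-u)$ fixes $U(t)$, and its Jacobian is
$A(J(u)-J(v))$. On the ball of radius $3\rho$ around $U(t)$, this Jacobian
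has norm at most $3N\cdot20\rho/\theta=1/5$. So $O(B)$ iterations from $v$
suffice.

It remains to address precision. Because the map is a contraction, it is
enough to carry out each iteration to within $2^{-B}\rho/10$. The powers of
$J(v)$ have norm at most $1$, and all coordinates are $O(\log N)$ in absolute
value (recall that $\lo\ge\min\{a,b\}/2$). So $O(B+\log N)$ bits suffice. One
processor can evaluate $F$ and $F'$ to this precision in time
$\poly(B,\log N)$. To avoid large powers, it computes $\hi$ as
$\max\{a,b\}(1+r^p)^{1/p}$, where $r=\min\{a,b\}/\max\{a,b\}$.
\end{proof}

\begin{lemma}[Predictor]\label{lem:predict}
Let $\delta=\theta/16$. Given $U(t)$ to within $\rho$, we can compute
$U(t+\delta)$ to within $\rho$ in time $\polylog N$.
\end{lemma}
\begin{proof}
Let $k=\lceil\log_2(16\theta/\rho)\rceil=O(\log N)$ and $\eta=\rho/k$. The
given vector is within $2\rho$ of $U(t+j\eta)$ for each $j=0,\dots,k$. Use
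Lemma~\ref{lem:correct} to compute these $k+1$ vectors to within $2^{-B}$.
For each coordinate, interpolate by a polynomial of degree $k$, and evaluate
it at $t+\delta$.

We bound the error. Since $k\eta\le\delta$, the absolute values of the
Lagrange coefficients at $t+\delta$ sum to at most
\[
\sum_{j=0}^k\frac{\delta^k}{\eta^k\,j!\,(k-j)!}
=\frac{(2\delta/\eta)^k}{k!}
\le\Bigl(\frac{2e\delta}{\rho}\Bigr)^k=:L.
\]
Let $c_j$ be the Taylor coefficients of $U_i$ at $t$. For $j\ge1$ and
$s<\theta$,
\[
|c_j|\,s^j
=\frac1\pi\left|\int_0^{2\pi}\im U_i(t+se^{\mathrm i\phi})\,
e^{-\mathrm ij\phi}\,d\phi\right|\le2\theta .
\]
Thus $|c_j|\le2\theta^{1-j}$. At distance $s\le\theta/2$ from $t$, the Taylor
polynomial of degree $k$ therefore errs by at most $4\theta(s/\theta)^{k+1}$.
Interpolation reproduces that polynomial exactly. So our error is at most
\[
4\theta\Bigl(\frac\delta\theta\Bigr)^{k+1}
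+4\theta L\Bigl(\frac\rho\theta\Bigr)^{k+1}+L2^{-B}
\ \le\ 8\theta\,2^{-k}+L2^{-B}\ \le\ \frac\rho2+L2^{-B},
\]
where we used $2e\delta/\theta<1/2$. Some $B=O(\log^2N)$ makes the last term,
together with all rounding, at most $\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
Start at $t_0=\lfloor\ln(\beta\rho/2)\rfloor$. There, every $\ln z$ in
\eqref{eq:trun} is within $\rho/2$ of $\ln\beta$. Substitute $\beta$ for
every $z$, and compute all the numbers $y$ and $y'$ in parallel. By (a), this
gives $U(t_0)$ to within $\rho$.

Apply Lemma~\ref{lem:predict} until $e^t\ge400N^3$, which takes $O(p\log N)$
steps. Exponentiating gives each wire of the $t$-run to within
$2N(e^\rho-1)<1/50$. Lemma~\ref{lem:end} completes the proof.
\end{proof}

Call a wire \emph{confirmed} if its computed soft value exceeds $1/4$. A wire
of soft value $0$ is never confirmed, and one of soft value at least $1/2$
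always is. With Lemmas~\ref{lem:faint} and~\ref{lem:heat}, this gives the
form in which we use soft runs.

\begin{corollary}\label{cor:confirm}
In time $\Ot(p)$, we can confirm a set of wires of a circuit $C$, all of
value $1$. At every moment, at most $8H_p(C)$ terminal wires of value $1$ are
unconfirmed. If $C$ has $m$ gates, then $8H_p(C)\le100m/p^2$.
\end{corollary}

\section{Narrow Circuits}\label{sec:width}

\subsection{Warmup: Filtering}

In $\SD$, the entry for institution $j$ on applicant $i$'s list acts as a
gate. Its inputs are the bits ``$i$ is still unmatched'' and ``$j$ is already
taken.'' After the entry is read, the first bit becomes their AND and the
second becomes their OR.

The filtering of \cite[Section 3.1]{GT24} discards an entry when the
institution is sure to be taken, or the applicant is sure to be matched
earlier. In both cases the first bit is at most the second. This inequality
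is all that is needed to discard the entry, even if neither bit is known.

\begin{observation}[cf.\ \cite{GR20}]\label{obs:bypass}
Suppose a gate consumes wires $a,b$ with $\val(a)\le\val(b)$. We may
\emph{bypass} it: delete it, identify its lower wire with $a$, and identify
its upper wire with $b$. This changes no value and does not increase the
width. Any set of such gates can be bypassed at once by pointer jumping.
\end{observation}

\subsection{The Order Circuit}

\paragraph{Building up to our construction.}
We want a circuit whose sinks tell us how to bypass each gate. Its wires will
assert inequalities between live wires of $C$. For example,
$\min\{a,b\}\le e$ follows from $a\le e$ \emph{or} $b\le e$, while
$\max\{a,b\}\le e$ follows from $a\le e$ \emph{and} $b\le e$. Together these
two deductions form one comparator gate. Moreover, once $C$ has compared $a$
and $b$, the old relation between them is no longer needed. We can output it
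and replace it by a constant.

\begin{definition}
The \emph{order circuit} $\Ord(C)$ has a wire $\pair ce$ for each ordered
pair of distinct wires of $C$ that are live at a common moment. Its nodes are
obtained by replacing the nodes of $C$, in order, as follows. In each case,
$e$ ranges over the wires that are live both before and after the node.
\begin{itemize}
\item A source emitting $c$ with bit $x$ becomes sources emitting $\pair ce$
      with bit $1-x$ and $\pair ec$ with bit $x$.
\item A sink consuming $c$ becomes sinks consuming $\pair ce$ and $\pair ec$.
\item A gate consuming $a,b$, with lower wire $\ell$ and upper wire $h$,
      becomes:
  \begin{itemize}
  \item gates consuming $\pair ae,\pair be$, with lower wire $\pair he$ and
        upper wire $\pair\ell e$;
  \item gates consuming $\pair ea,\pair eb$, with lower wire $\pair e\ell$
        and upper wire $\pair eh$;
  \item two sinks, consuming $\pair ab$ and $\pair ba$;
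  \item two sources, emitting $\pair\ell h$ with bit $1$ and $\pair h\ell$
        with bit $0$.
  \end{itemize}
\end{itemize}
\end{definition}

Each pair is emitted once, when its later member appears, and consumed once,
when its first member disappears. So $\Ord(C)$ is a circuit. If $C$ has $m$
gates and width $w$, then $\Ord(C)$ has at most $2wm$ gates and polynomially
many wires.

\begin{lemma}\label{lem:order}
Exactly one of $\pair ce$ and $\pair ec$ has value $1$. If $\pair ce$ has
value $1$, then $\val(c)\le\val(e)$ in $C$.
\end{lemma}
\begin{proof}
We use induction over the nodes of $C$. Both claims are immediate for pairs
emitted by sources of $\Ord(C)$. At a gate of $C$, the other new pairs have
values
\begin{align*}
\pair he&=\pair ae\wedge\pair be, & \pair eh&=\pair ea\vee\pair eb,\\
\pair\ell e&=\pair ae\vee\pair be, & \pair e\ell&=\pair ea\wedge\pair eb.
\end{align*}
By De Morgan's laws and the induction hypothesis, the two entries of each row
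are complementary. Each of the four formulas is a valid deduction, since $h$
carries the maximum of the two inputs and $\ell$ carries their minimum.
\end{proof}

\begin{theorem}\label{thm:width}
A circuit of width $w$ can be evaluated deterministically in time
$\Ot(\sqrt w)$.
\end{theorem}
\begin{proof}
Let $C$ have $m$ gates. Apply Corollary~\ref{cor:confirm} to $\Ord(C)$ with
$p=20\lceil\sqrt w\,\rceil$. Consider a gate of $C$ with inputs $a,b$. If
$\pair ab$ or $\pair ba$ is confirmed, then Lemma~\ref{lem:order} gives an
inequality between $\val(a)$ and $\val(b)$. Bypass all such gates.

For each remaining gate, one of $\pair ab$ and $\pair ba$ has value $1$ but
is unconfirmed. That wire is consumed by a s, so it is terminal at the last
moment. Different gates give different wires. The number of remaining gates
is therefore at most
\[
\frac{100\cdot2wm}{p^2}\le\frac m2.
\]
The new circuit still has width at most $w$. After $O(\log m)$ repetitions,
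each taking time $\Ot(\sqrt w)$, no gate remains. Every original wire has
then been identified with a wire emitted by a source, which gives its value.
\end{proof}

\section{Circuits of Bounded Size or Depth}\label{sec:size}

We next apply a soft run to the circuit itself, and filter out the wires that
it determines.

\begin{lemma}[Narrowing]\label{lem:narrow}
Let $K=8H_p(C)+8H_p(C^*)$. In time $\Ot(p)$, we can reduce the evaluation of
$C$ to that of a circuit $C'$ of width at most $K+2$. The circuit $C'$ has no
more gates than $C$, and no greater depth. If $C$ has depth at most $d$, then
$C'$ has at most $dK$ gates.
\end{lemma}
\begin{proof}
Apply Corollary~\ref{cor:confirm} to both $C$ and $C^*$. Call a wire
\emph{settled} if it is confirmed in either. We know the value of every
settled wire, and all wires emitted by sources are settled. Each wire has
value $1$ in one of the two circuits, so an unsettled wire is faint in one of
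them. By Lemma~\ref{lem:faint}, at most $K$ live wires are unsettled at any
moment.

Form $C'$ from the gates that have an unsettled output, in their original
order. Keep each unsettled input of such a gate; it is emitted by another
kept gate. Supply each settled input from a new source, placed immediately
before the gate and labeled by the known value. Send each output that is left
without a consumer to a new sink, placed immediately after its gate.

By induction, the kept gates see the same values as in $C$. So evaluating
$C'$ determines all unsettled wires. Neither the depth nor the number of
gates has grown. At each moment of $C'$, all but at most two live wires are
unsettled wires that are live at the corresponding moment of $C$. This bounds
the width.

For the last claim, let the \emph{level} of a gate be the largest number of
gates on a path ending with it. List the nodes of $C$ with the sources first,
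then the gates by level, then the sinks. Values and soft values do not depend
on the listing, so Lemma~\ref{lem:faint} applies to this one too. In it, all
wires emitted by gates of one level are live at a common moment. Hence each
level contains at most $K$ kept gates.
\end{proof}

\begin{theorem}\label{thm:size}
A circuit with $m$ gates can be evaluated deterministically in time
$\Ot(m^{1/4})$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:narrow} with $p=\lceil m^{1/4}\rceil+1$. Then
$K\le200m/p^2\le200\sqrt m$, so Theorem~\ref{thm:width} evaluates $C'$ in
time $\Ot(m^{1/4})$.
\end{proof}

\begin{theorem}\label{thm:depth}
A circuit of depth $d$ can be evaluated deterministically in time
$\Ot(\sqrt d)$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:narrow} with $p=20\lceil\sqrt d\,\rceil$. If $C$ has $m$
gates, then $C'$ has at most $200dm/p^2\le m/2$ gates, and depth at most $d$.
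Repeat until no gate remains.
\end{proof}

\section{Greedy Matching}\label{sec:matching}

\subsection{Two-Sided Circuits}

The circuits that arise from matching have a special form, which gives a
second bound on their heat.

\begin{definition}
A circuit is \emph{two-sided} if its wires can be labeled \emph{left} and
\emph{right} so that every gate consumes one wire of each kind, emits a left
wire as its lower output, and emits a right wire as its upper output.
\end{definition}

The dual of a two-sided circuit is two-sided, with the labels exchanged.

\begin{proposition}\label{prop:twosided}
Let $C$ be a two-sided circuit with $s$ sources and $M\ge1$ gates. Let
$\Lambda=2\ln(3M)$, and suppose $p\ge2\Lambda$. Then
\[
H_p(C)\le\frac{(4\Lambda+2)s}{p}+1.
\]
\end{proposition}
\begin{proof}
At each gate, let $x\ge0$ be the soft value of the left input minus that of
the left output. The sum of $x$ over all gates telescopes. It equals the
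total soft value of the left wires emitted by sources, minus that of the left
wires consumed by sinks. Soft values are nonnegative, so $\sum x\le s$.

Now take a gate of positive heat, with soft inputs $a\le b$, and put $r=a/b$.
One of the two factors of its heat is $x$, and the other is at most $b-\lo$.
We distinguish two cases.

\textbf{(Case 1: $r\ge1-\Lambda/p$.)}
Here $r\ge1/2$, so Lemma~\ref{lem:heat} gives $b-\lo\le(4\Lambda+2)/p$. These
gates have total heat at most $(4\Lambda+2)s/p$.

\textbf{(Case 2: $r<1-\Lambda/p$.)}
Since $p\ge4$, Lemma~\ref{lem:heat} bounds the heat by
$r^{p-2}\le e^{-\Lambda(p-2)/p}\le e^{-\Lambda/2}=1/(3M)$. These gates have
total heat less than $1$.
\end{proof}

\begin{theorem}\label{thm:matching}
Given a graph with $n$ vertices and an ordering of its $m$ edges, the greedy
matching can be computed deterministically in time
$\Ot(\min\{n^{1/3},m^{1/4}\})$.
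\end{theorem}
\begin{proof}
We use the standard simulation of greedy matching by comparators
(cf.\ \cite{MS92,CFL14}), on two copies of the vertex set. For each vertex
$v$, draw a left line $L_v$ starting at $1$ and a right line $R_v$ starting
at $0$. For each edge $\{u,v\}$ in order, apply the two gates
\[
(L_u,R_v)\leftarrow(L_u\wedge R_v,\ L_u\vee R_v),\qquad
(L_v,R_u)\leftarrow(L_v\wedge R_u,\ L_v\vee R_u).
\]
By induction, between edges, $L_v$ says that $v$ is free and $R_v$ says that
$v$ is matched. Indeed, after $\{u,v\}$ is scanned, $u$ is free exactly when
it was free and $v$ was matched. Likewise, $v$ is matched exactly when it was
matched or $u$ was free. The edge belongs to the greedy matching if and only
if $L_u=L_v=1$ just before its gates.

This circuit has $2m$ gates, so Theorem~\ref{thm:size} gives the bound
$\Ot(m^{1/4})$.

The circuit and its dual are also two-sided, with $2n$ sources each. Take
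$\Lambda=2\ln(6m)$ and $p=\lceil2\Lambda n^{1/3}\rceil$. By
Proposition~\ref{prop:twosided}, both have heat $O(n^{2/3})$. So
Lemma~\ref{lem:narrow} produces a circuit of width $O(n^{2/3})$ in time
$\Ot(n^{1/3})$. Theorem~\ref{thm:width} evaluates that circuit within the
same bound.
\end{proof}

\subsection{Applications to Matching Mechanisms}

A marriage or roommates market with strict preferences is \emph{globally
ranked} if its mutually acceptable pairs have a linear order that agrees with
every participant's preferences. This holds, for instance, when one side of a
marriage market shares a master list.

\begin{corollary}\label{cor:sd}
Consider a one-to-one market with $n$ participants and preference lists of
total length $m$. The outcome of $\SD$ can be computed deterministically in
time $\Ot(\min\{n^{1/3},m^{1/4}\})$. So can the unique stable matching, if
the market is globally ranked.
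\end{corollary}
\begin{proof}
For $\SD$, order the list entries first by the applicant's place in the queue
and then by her preferences. The greedy matching for this order is the
outcome of $\SD$.

For a globally ranked market, find a consistent order of the pairs by
topological sorting. The members of the first pair rank each other first
among their mutually acceptable partners, so every stable matching contains
that pair. Once they are matched, neither can belong to a blocking pair.
Deleting them and repeating shows that the greedy matching is the unique
stable matching.

In both cases, Theorem~\ref{thm:matching} applies.
\end{proof}

\end{document}
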